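# Darcy's and Brinkman's laws as hydrodynamic and homogenization limits of the Boltzmann equation in dilute perforated domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the hard sphere Boltzmann equation on a three-dimensional torus perforated by periodically arranged, diffusely reflecting particles of size $\varepsilon^\alpha$ at distances of order $\varepsilon$. The mean free path $\varepsilon^\beta$ vanishes together with $\varepsilon$. For every $\alpha>1$ and an explicit interval of exponents $\beta$, we identify the limit for data with variations of order one. The critical particle size is $\varepsilon^{3/2}$. Smaller particles leave the compressible Euler equations unchanged. Critical particles add a nonlinear Brinkman force and a heat exchange term, at arbitrary Mach number. Larger particles lead to a compressible Darcy law, globally in time. Its resistance is Epstein's for particles smaller than the mean free path and Stokes' for larger ones. In the second case the limit is the porous medium system that Höfer, Kowalczyk and Schwarzacher conjectured for the Navier–Stokes equations.

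## 1. Introduction

### 1.1. Setting and description of the main results

Let $\Omega=(\mathbb R/2\mathbb Z)^3$ and let $\varepsilon\to0$ with $1/\varepsilon\in\mathbb N$. The reference particle $T\Subset B_1$ is the closure of a smooth domain and has connected complement. For $\alpha>1$ we put
$$\mathbb L_\varepsilon=2\varepsilon\mathbb Z^3/2\mathbb Z^3,\qquad \Omega_\varepsilon=\Omega\setminus\bigcup_{z\in\mathbb L_\varepsilon}(z+\varepsilon^\alpha T).$$
The unit normal $n$ always points into the particles.

The domain is filled with a hard sphere gas of mean free path $\ell=\varepsilon^\beta$. The particles have temperature one and reflect the molecules diffusely. With $M$ the standard Gaussian and a time scale $\delta=\delta_\varepsilon$, the distribution function solves
$$\begin{cases}\delta\,\partial_tF_\varepsilon+v\cdot\nabla_xF_\varepsilon=\ell^{-1}Q(F_\varepsilon,F_\varepsilon)&\text{in }\Omega_\varepsilon\times\mathbb R^3,\\[2pt] F_\varepsilon=\mathcal PF_\varepsilon:=\sqrt{2\pi}\,M\int (v'\cdot n)_+F_\varepsilon(v')\,dv'&\text{for }x\in\partial\Omega_\varepsilon,\ v\cdot n<0.\end{cases}\tag{1.1}$$
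Starting from local Maxwellians, we prove the following limits. In the first three rows $T$ is convex.

| particle size | mean free path | $\delta$ | limit |
|---|---|---|---|
| $\alpha>\frac32$ | $0<\beta<1$ | $1$ | compressible Euler equations |
| $\alpha=\frac32$ | $0<\beta<1$ | $1$ | Euler equations with Brinkman force |
| $1<\alpha<\frac32$ | $3-2\alpha<\beta<9-6\alpha$, $\ \beta\le1$ | $\varepsilon^{3-2\alpha}$ | Darcy's law $\rho\mathcal R_0u=-\nabla\rho$ |
| $1<\alpha<\frac97$ | $\alpha<\beta<\frac34(3-\alpha)$ | $\varepsilon^{3-\alpha-\beta}$ | Darcy's law $\mu\mathcal Ru=-\nabla\rho$ |

Both Darcy laws are coupled to $\partial_t\rho+\operatorname{div}(\rho u)=0$. They hold for all times and for every smooth positive initial density. The matrix $\mathcal R$ is the Stokes resistance and $\mathcal R_0$ is its free molecular counterpart. For small density variations the last row extends to $1<\alpha<\beta<3-\alpha$, and hence to all $\alpha<3/2$.

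### 1.2. Heuristics leading to the critical size

In a slow stream of velocity $u$, a particle of size $a$ feels a force of order $\ell au$ if $a\gg\ell$. This is Stokes' law, since the viscosity is of order $\ell$. If $a\ll\ell$, the incident molecules are undisturbed and the force is of order $a^2u$ (Epstein [Eps24]). The friction coefficient of the whole array is therefore
$$\varepsilon^{-3}\min\{\ell\varepsilon^\alpha,\varepsilon^{2\alpha}\}\le\varepsilon^{2\alpha-3}.$$
For $\alpha>3/2$ it vanishes whatever the mean free path is. For $\alpha=3/2>\beta$ it is of order one. When it diverges, friction dominates inertia and the particles impose their temperature on the gas. One then expects an isothermal Darcy law, with $\delta$ equal to the inverse friction coefficient.

The critical exponent $3$ of the Navier–Stokes theory results from using Stokes' law with viscosity one. For a gas with sound speed one this means $\ell\sim1$, so the particles are then far below the scale on which Stokes' law holds.

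### 1.3. Previous results

For incompressible fluids, Allaire [All90] found Darcy's law for $1<\alpha<3$, Brinkman's law for $\alpha=3$, and no effect for $\alpha>3$. Incompressible Euler–Brinkman equations are derived from the Navier–Stokes equations in [Höf23, HH26].

For the compressible Navier–Stokes equations, the case $\alpha=1$ is treated in [Mas02, HNO24, GBNN26], and negligible particles in [LS18, OP23]. Höfer, Kowalczyk and Schwarzacher [HKS21] treated $1<\alpha<3$ at low Mach number, and Bella and Oschmann [BO22] did so for $\alpha=3$. In both papers the limit is incompressible. Conjecture 1.1 of [HKS21] predicts a compressible Darcy law with resistance $\mathcal R$ for $\alpha<3/2$, and the same paper asks what happens for $\alpha\ge3/2$.

Höfer, Nečasová and Oschmann [HNO24] observed that a fluid model is only meaningful if the mean free path is small compared with the particles. In our variables, their formal range for Darcy's law is $\alpha\le\beta<3/2$. They found no scaling that leads to a compressible Brinkman law.

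On the kinetic side, formal derivations are available for porous media [CD03] and for Euler equations with drag [DGR19]. The linear Boltzmann equation with periodic absorbing holes is homogenized in [BCG10]. Rigorous results for the nonlinear equation concern a single obstacle [EGM18], thin layers [Ich20], and the Euler limit without obstacles [Caf80, GJJ10]. We know of no earlier rigorous result for the nonlinear equation with a dilute array of particles.

### 1.4. Significance and open problems

The table is a compressible analogue of Allaire's classification, for a model that remains valid at the scale of the particles. It addresses both questions of [HKS21] for a Boltzmann gas. The last row is their conjectured system, with the pressure of an isothermal ideal gas, and the first two rows identify the limit for $\alpha\ge3/2$. We make no claim about these questions for the Navier–Stokes equations themselves.

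We do not expect our intervals for $\beta$ to be optimal. In particular, the last row should hold for all $\alpha<\beta<3/2$ without smallness of the data. We also do not treat $\alpha=\beta$, outer walls, or non-periodic arrays.

The proofs use no Hilbert expansion. Solutions are not smooth near the particles, so we replace derivatives by difference quotients along $\mathbb L_\varepsilon$, which preserve the boundary condition. This device is known in elliptic homogenization [MS92]. Here it is effective because a discrete Sobolev norm over all cells, taken pointwise in the cell variable, obeys the same estimates along characteristics as the solution. We combine it with:

- Guo's $L^2$–$L^\infty$ method [Guo10, GJJ10];
- the micro-macro decomposition of [LYY04] and velocity averaging [GLPS88];
- the test function method of [EGKM18, BCMT23], which we adapt to detect the weak damping by dilute particles.

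### 1.5. Organization of the paper

Section 2 states the results and Section 3 contains the common tools. Section 4 treats $\alpha\ge3/2$ and Section 5 treats $\alpha<3/2$. In each case the uniform estimates come first and the passage to the limit second.

## 2. Statement of the main results

### 2.1. Notation

The collision operator is $Q(F,H)=Q^+(F,H)-F\,\nu[H]$, where
$$Q^+(F,H)=\int_{\mathbb R^3}\!\int_{S^2}|(v-v_*)\cdot\omega|\,F(v')H(v_*')\,d\omega\,dv_*,\qquad \nu[H]=2\pi\!\int|v-v_*|H(v_*)\,dv_*,$$
with $v'=v-((v-v_*)\cdot\omega)\omega$ and $v'_*=v+v_*-v'$. For hard spheres $Q^+$ is symmetric.

We write $\nu=(1+|v|^2)^{1/2}$ and $\psi=(1,v,|v|^2/2)$. The Maxwellian with density $\rho$, velocity $u$ and temperature $\theta$ is denoted by $\mathcal M_U$, where
$$U=\int\psi\mathcal M_U\,dv=(\rho,\rho u,E),\qquad E=\tfrac12\rho(|u|^2+3\theta).$$

Given $\theta_1>1/2$, let $M_1$ be the centred Maxwellian of density one and temperature $\theta_1$, and put
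$$w=\nu^4M_1^{-1/2},\qquad\|F\|_X=\operatorname*{ess\,sup}_{x,v}w|F|,\qquad \|F\|^2=\int_{\Omega_\varepsilon}\!\int\frac{F^2}{M_1}\,dv\,dx.$$
A *solution* is a function $F\ge0$, with $\|\nu F\|_X$ locally bounded in time, that satisfies the equation along almost every characteristic together with the boundary condition.

### 2.2. Main result for critical and small particles

The limit system is
$$\begin{cases}\partial_t\rho+\operatorname{div}(\rho u)=0,\\ \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla(\rho\theta)=-\zeta\,\mathcal F(U),\\ \partial_tE+\operatorname{div}((E+\rho\theta)u)=-\zeta\,\mathcal H(U),\end{cases}\tag{2.1}$$
where $\zeta=1$ for $\alpha=3/2$ and $\zeta=0$ for $\alpha>3/2$. The force and the energy exchange are
$$(0,\mathcal F,\mathcal H)(U)=\frac18\int_{\partial T}\int(v\cdot n)_+(\psi-\psi_n)\,\mathcal M_U\,dv\,dS,\qquad\psi_n=\big(1,-\sqrt{\pi/2}\,n,\,2\big).\tag{2.2}$$
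The vector $\psi_n$ is the mean of $\psi$ over the flux of re-emitted molecules.

**Theorem 2.1.** *Let $T$ be convex, $\alpha\ge3/2$, $0<\beta<1$ and $\delta=1$. Let $U^0$ be a smooth solution of (2.1) on $[0,t_0]\times\Omega$ with positive density. Assume that there is $\theta_1$ with*
$$\tfrac12\max\{1,\max\theta\}<\theta_1<\min\theta.\tag{2.3}$$
*Then, for small $\varepsilon$, problem (1.1) with datum $\mathcal M_{U^0(0)}$ has a unique solution on $[0,t_0]$. It is bounded in $X$ uniformly in $\varepsilon$, and*
$$\sup_{t\le t_0}\|F_\varepsilon-\mathcal M_{U^0}\|\to0.$$

The density and the velocity are not restricted in size. A condition like (2.3) is customary for Gaussian weights; see [GJJ10].

### 2.3. Main result for large particles

Let $1<\alpha<3/2$. We distinguish an Epstein case and a Stokes case:

- **(E)** $T$ is convex, $3-2\alpha<\beta\le1$ and $\delta=\varepsilon^{3-2\alpha}$.
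- **(S)** $\alpha<\beta<3-\alpha$ and $\delta=\varepsilon^{3-\alpha-\beta}$.

The resistance matrices are
$$\mathcal R_0=\frac1{8\sqrt{2\pi}}\int_{\partial T}\Big(I+\big(1+\tfrac\pi2\big)n\otimes n\Big)dS,\qquad \mathcal R_{ik}=\frac18\int_{\mathbb R^3\setminus T}\nabla w_i:\nabla w_k.$$
Here $w_k$ is the Stokes flow that vanishes on $\partial T$ and tends to $e_k$ at infinity. The viscosity is $\mu=\frac1{10}\int A:\hat A\,M\,dv$, where
$$A=v\otimes v-\tfrac13|v|^2I,\qquad \hat A=\mathcal L^{-1}A,\qquad\mathcal Lg=-M^{-1}\big(Q(M,Mg)+Q(Mg,M)\big).$$

**Theorem 2.2.** *Assume (E) or (S), and take $\theta_1=1$. Let $\eta=\varepsilon^m$, with $m\ge0$, satisfy*
$$\mathrm{Re}:=\eta\,\delta^{3/2}\ell^{-1/2}\to0.\tag{2.4}$$
*Let $p_0\in C^\infty(\Omega)$, with $1+p_0>0$ if $m=0$. Then, for small $\varepsilon$, problem (1.1) with datum $(1+\eta p_0)M$ has a unique global solution. It satisfies*
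$$\sup_{t\ge0}\Big\|\frac{F_\varepsilon-M}\eta-pM\Big\|\to0,\qquad J_\varepsilon:=\frac{1_{\Omega_\varepsilon}}{\eta\delta}\int vF_\varepsilon\,dv\overset{*}{\rightharpoonup}\rho u\quad\text{in }L^\infty(0,\infty;L^2(\Omega)).$$
*Here $\rho=1+p$ if $m=0$, and $\rho=1$ if $m>0$. The pair $(p,u)$ is the smooth solution of*
$$\partial_tp+\operatorname{div}(\rho u)=0,\qquad p(0)=p_0,\qquad-\nabla p=\begin{cases}\rho\mathcal R_0u&\text{in case (E)},\\ \mu\mathcal Ru&\text{in case (S)}.\end{cases}\tag{2.5}$$
*If $m=0$, then also $\sup_{t\ge0}\|F_\varepsilon-\rho M\|_X\to0$.*

For $m=0$, condition (2.4) gives the last two rows of the table. The quantity $\mathrm{Re}$ is the Reynolds number based on the screening length $\sqrt{\ell\delta}$.

System (2.5) is a heat equation or a porous medium equation with positive datum. By classical parabolic theory, its solution obeys the maximum principle, is bounded in every $C^k$, and converges in every $C^k$ to the mean of $p_0$.

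## 3. Preparations

Constants are independent of $\varepsilon$ unless stated otherwise. An estimate containing $\kappa$ and $C_\kappa$ holds for every $\kappa>0$.

### 3.1. Kinetic units and lattice differences

Put $y=x/\ell$, $s=t/(\delta\ell)$, $\nabla=\nabla_y$ and $D=\partial_s+v\cdot\nabla$. The equation becomes $DF=Q(F,F)$ in $\mathcal O=\Omega_\varepsilon/\ell$. We set
$$r=\varepsilon^\alpha/\ell,\qquad R=\varepsilon/\ell,\qquad\lambda=\min\{r,r^2\}R^{-3}.$$
The reference cell is $P=(-R,R)^3$ and its fluid part is $Y=P\setminus rT$. In all our cases $\lambda\to0$.

In case (S) we have $1\ll r\ll R$. In Theorem 2.1 and in case (E) the particle is convex, $R\le1$ and $r\to0$. We call the latter the *free molecular geometry*.

Integrals over all of $\mathcal O$, $\partial\mathcal O$ or $\mathbb T=\Omega/\ell$ carry the factor $\ell^3$, while integrals over one cell or ball do not. Thus the volume element on $\mathcal O$ is $dx$, and $\partial\mathcal O$ has measure $|\partial T|r^2R^{-3}$. For a cell-periodic function, $\int_{\mathcal O}=R^{-3}\int_Y$.

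For $i=1,2,3$ define
$$\partial_ig(y)=\frac{g(y+2Re_i)-g(y)}{2\varepsilon}.$$
We write $\partial=(\partial_1,\partial_2,\partial_3)$ and use multi-indices $\partial^j$. These operators commute with $D$ and $\mathcal P$. The quantities
$$|g|_k^2(y,v)=\varepsilon^3\sum_{z\in\mathbb L_\varepsilon}\sum_{|j|\le k}|\partial^jg(y+z/\ell,v)|^2,\qquad|g|_\infty(y,v)=\max_{z\in\mathbb L_\varepsilon}|g(y+z/\ell,v)|$$
are cell-periodic functions of $y$.

Let $\|g\|_\pm=\|\nu^{\pm1/2}g\|$. An additional index $k$ means that the norm is applied to $|g|_k$, as in $\|g\|_k$, $\|g\|_{+,k}$ and $\|g\|_{X,k}$. By translation invariance, $\|g\|_k^2=\sum_{|j|\le k}\|\partial^jg\|^2$.

**Lemma 3.1.** *For $2\le k\le4$ and $|j|\le k$,*
$$|a|_\infty+|a|_{k-1}\le\kappa|a|_k+C_\kappa|a|_0,\tag{3.1}$$
$$|ab|_k\le C\big(|a|_\infty|b|_k+|a|_k|b|_\infty\big),\tag{3.2}$$
$$|[\partial^j,a]b|_0\le\kappa|a|_\infty|b|_k+C_\kappa|a|_k|b|_\infty,\tag{3.3}$$
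$$|[\partial^j,a]b|_0\le C|a|_4|b|_3.\tag{3.4}$$

*Proof.* The discrete Fourier transform gives (3.1). The Gagliardo–Nirenberg inequality
$$\|\partial^ia\|_{\ell^{2k/|i|}}\le C|a|_\infty^{1-|i|/k}|a|_k^{|i|/k}$$
has its usual proof, with summation by parts. The Leibniz rule holds up to lattice translations. Hölder's and Young's inequalities then give (3.2). They also give (3.3), because in each term of the commutator at least one difference falls on $a$. For (3.4), estimate the factor containing $a$ in $\ell^\infty$ if it carries at most two differences, and the factor containing $b$ otherwise. ∎

We also use the moving average
$$\mathsf Ag(y)=\frac1{|Y|}\int_{(y+P)\cap\mathcal O}g.$$
It preserves constants, commutes with $\partial^j$ and is bounded on $L^2$. Its derivative is a difference of integrals over opposite faces of $y+P$. Hence
$$\sup_y|\nabla\mathsf Ag|_k\le C\ell\sup_y|\partial g|_k.\tag{3.5}$$

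### 3.2. The collision operator

In this subsection the norms refer to $v$ only.

**Lemma 3.2.** *We have*
$$\|Q^+(F,H)\|_-+\|F\nu[H]\|_-\le C\|F\|_+\|H\|_+,\tag{3.6}$$
$$\|\nu\,Q^+(F,H)\|_X\le C\|F\|_X\|H\|_X,\tag{3.7}$$
$$\|\nu^{-1}Q^+(F,H)\|_X+\|\nu^{-1}F\nu[H]\|_X\le\|F\|_X\Big(\kappa\|H\|_X+C_\kappa\int|H|\,dv\Big).\tag{3.8}$$
*If $\mathcal M$ is a Maxwellian of temperature less than $2\theta_1$, then*
$$\|Q^+(\mathcal M,H)\|+\|\mathcal M\nu[H]\|\le C\|H\|.\tag{3.9}$$

*Proof.* These bounds are classical, and we recall the arguments. Estimate (3.6) follows from the Cauchy–Schwarz inequality and $M_1(v)M_1(v_*)=M_1(v')M_1(v_*')$.

For (3.7), conservation of energy gives
$$\frac{w(v)}{w(v')w(v'_*)}\le CM_1(v_*)^{1/2}\big(\nu(v')^{-4}+\nu(v_*')^{-4}\big).$$
For hard spheres, $v'$ and $v'_*$ are uniformly distributed on a sphere of diameter $|v-v_*|$. The integral of $\nu^{-4}$ over any sphere is bounded. So the $\omega$-integral is at most $CM_1(v_*)^{1/2}|v-v_*|^{-1}$, and (3.7) follows.

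Carleman's representation reads
$$Q^+(F,H)(v)=c\int\frac{H(v')}{|v-v'|}\int_{v+(v-v')^\perp}F\,dS\,dv'.$$
It bounds $|Q^+(F,H)|$ by $C\|F\|_X\int|v-v'|^{-1}|H(v')|\,dv'$. Splitting off a small ball around $v$ gives the gain part of (3.8) for bounded $v$. For large $v$ use (3.7). The loss part follows from $|\nu[H]|\le C\nu\int\nu|H|\,dv$.

Finally, let $\mathcal M\le Ce^{-b|v|^2}$ with $b>a:=1/(4\theta_1)$, and put $e=(v-v')/|v-v'|$. After conjugation with $M_1^{-1/2}$, the Carleman kernel is at most
$$C|v-v'|^{-1}e^{-(b-a)(v\cdot e)^2-a(v'\cdot e)^2}\le C|v-v'|^{-1}e^{-c|v-v'|^2}.$$
This proves the gain part of (3.9). The loss part is immediate. ∎

Both parts of $Q$ have positive kernels. By Minkowski's inequality, Lemma 3.1 may therefore be applied under the collision integral before Lemma 3.2 is used. We do so without further comment.

Let $L_{\mathcal M}f=-Q(\mathcal M,f)-Q(f,\mathcal M)$. This operator is symmetric in $L^2(\mathcal M^{-1})$, and its kernel is spanned by the components of $\psi\mathcal M$. If $f^\perp$ is the part of $f$ orthogonal to the kernel, then
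$$\int\frac{fL_{\mathcal M}f}{\mathcal M}\,dv\ge c\int\frac{\nu(f^\perp)^2}{\mathcal M}\,dv,\tag{3.10}$$
locally uniformly in the parameters of $\mathcal M$; see [CIP94, Chapter 7].

### 3.3. Estimates along characteristics

Suppose that $g$ and $\nu^{-1}Dg$ are bounded in $X$. Then $g$ has traces obeying the same bounds, it is continuous in time for $\|\cdot\|$, and Green's formula holds [CIP94, Chapter 9].

**Lemma 3.3.** *Fix $\varepsilon$, and let $F_0\ge0$ with $\|\nu F_0\|_X<\infty$. There is a unique maximal solution.*

*If $\|F\|_X\le K$ on a bounded interval $[0,s_1)$, then the solution extends beyond $s_1$, and $\|F\|_X\le C_*K$ on a slightly longer interval. The constant $C_*$ depends only on $\theta_1$.*

*If $F_0=\rho_0M$ with $\rho_0$ smooth, then $F$ is locally Lipschitz in time with values in $X$.*

*Proof.* Consider $Df+\nu_1f=h$ with $\nu_1\ge0$ and diffuse reflection. On a short time interval, at most half of the flux $(v\cdot n)_+M\,dv$ at any boundary point has come from the boundary. Iteration over the reflections therefore solves this problem, preserves positivity, and gives
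$$\|f(s)\|_X\le\tfrac12C_*\Big(\|f(0)\|_X+\int_0^s\|h\|_X\Big).$$
The same holds with the weight $\nu w$.

Define $F^{k+1}$ by $DF^{k+1}+\nu[F^k]F^{k+1}=Q^+(F^k,F^k)$. By (3.7), $\|F^k\|_X\le C_*\|F_0\|_X$ on an interval whose length depends only on $\varepsilon$ and $\|F_0\|_X$. Since (3.7) gains a power of $\nu$, the norms $\|\nu F^k\|_X$ are bounded there as well. Hence
$$\|F^{k+1}-F^k\|_X(s)\le C_\varepsilon\int_0^s\|F^k-F^{k-1}\|_X.$$
This gives existence and the continuation statement. The same estimate gives uniqueness and Lipschitz dependence on the datum.

If $F_0=\rho_0M$, then $F_0$ satisfies the boundary condition and $Q(F_0,F_0)=0$. The difference estimate yields $\|F(\tau)-F_0\|_X\le C_\varepsilon\tau$. It remains to compare $F(\cdot+\tau)$ with $F$. ∎

Regard $\mathcal O$ as a periodic subset of $\mathbb R^3$. Let $\tau_b(y,v)$ be the first time at which the backward ray $y-\tau v$ meets a particle. Let $\mathcal V(y)$ be the set of velocities whose backward ray misses the particle in the cell of $y$.

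In the free molecular geometry, $\mathcal V(y)$ contains a half-space, by convexity. For $y\in\partial\mathcal O$ we take $\mathcal V(y)=\{v\cdot n>0\}$. Another particle, at distance $d_i\ge cR$, subtends a solid angle of at most $Cr^2d_i^{-2}$. Consequently
$$\int_{\mathcal V(y)}e^{-c\tau_b}\nu^3w^{-1}\,dv\le C\sum_i\frac{r^2}{d_i^2(1+d_i)^2}\le C\lambda.\tag{3.11}$$

Let $\mathsf g\ge0$, and put $S=\sup w\mathsf g<\infty$ and $\mathsf n=\int\mathsf g\,dv$. Suprema are taken over the time interval under consideration. We call $\mathsf g$ a *subsolution with datum $a$* if, also at boundary points with $v\cdot n>0$,
$$\begin{aligned}w\mathsf g(s,y,v)\le{}&1_{\tau_b<s}\,e^{-c\nu\tau_b}\,w\mathsf g(s-\tau_b,y-\tau_bv,v)\\&+a+\kappa S+C_\kappa\int_0^{\min\{s,\tau_b\}}\nu e^{-c\nu\tau}\,\mathsf n(s-\tau,y-\tau v)\,d\tau.\end{aligned}\tag{3.12}$$

Such inequalities come from Duhamel's formula for $Dg+\nu_1g=h$ with $\nu_1\ge c\nu$, when $h$ is estimated by (3.8). The datum collects the initial value and the remaining sources. All lattice translates have the same characteristics, so Duhamel's inequality passes to $|g|_k$ and $|g|_\infty$ by Minkowski's inequality.

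Let $\mathsf r\le S$ be the positive part of the difference between $w\mathsf g$ and the first term on the right of (3.12). Put
$$\Lambda=\sup_{s,y}\int_{B_1(y)\cap\mathcal O}\mathsf n.$$

**Lemma 3.4.** *Let $\mathsf g$ be a subsolution with datum $a$.*

*(i) We have $\int\nu^3w^{-1}\mathsf r\,dv\le\kappa S+C_\kappa\Lambda+Ca$. In the free molecular geometry,*
$$\int_{\mathcal V(y)}\nu^3\mathsf g\,dv\le(\kappa+C\lambda)S+C_\kappa\Lambda+Ca.$$

*(ii) If $\mathsf g\le\mathcal P\mathsf g$ on the boundary for $v\cdot n<0$, then $S\le C(\Lambda+a)$.*

*Proof.* (i) Integrate the last term of (3.12) against $\nu^3w^{-1}$. Times $\tau\le\tau_0$ contribute at most $C_\kappa\tau_0S$. For $\tau\ge\tau_0$, extend $\mathsf n$ by zero. The integral of $\mathsf n(s-\tau,y-\tau v)$ over a unit cube of velocities is at most $C(1+\tau^{-3})\Lambda$. Sum over the cubes, integrate in $\tau$, and choose $\tau_0$ small. The second bound then follows from (3.11).

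(ii) Let $B=\sup\sqrt{2\pi}\int(v\cdot n)_+\mathsf g\,dv$ on the boundary. Then
$$\mathsf g\le e^{-c\nu\tau_b}BM+\mathsf r/w.$$
We claim that $\sqrt{2\pi}\int(v\cdot n)_+e^{-c\nu\tau_b}M\,dv\le1-c$. In the free molecular geometry this follows from (3.11). In case (S), $\mathcal O$ satisfies a uniform interior ball condition, so $|v|\tau_b\ge c$ on the cone $v\cdot n\ge|v|/2$. This proves the claim.

By (i), $B+\sup\mathsf n\le\kappa'S+C_{\kappa'}\Lambda+Ca$ for every $\kappa'>0$. By (3.12),
$$S\le CB+a+\kappa S+C_\kappa\sup\mathsf n.$$
Choose first $\kappa$ and then $\kappa'$ small. ∎

When $R\le1$ and $\mathsf g$ is cell-periodic, we have $\Lambda\le C\sup_s\int_{\mathcal O}\mathsf n$.

## 4. Homogenization for critical and small particles

In this section $\lambda=\zeta_\varepsilon\ell$ with $\zeta_\varepsilon=\varepsilon^{2\alpha-3}\le1$. Moreover $\varepsilon\le\ell$ and $R\to0$. We put
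$$\mathcal M^0=\mathcal M_{U^0},\qquad U=\mathsf A\int\psi F\,dv,\qquad\mathcal M=\mathcal M_U,\qquad f=F-\mathcal M,\qquad L=L_{\mathcal M}.$$
The conservation laws and the boundary condition give
$$\partial_tU+\operatorname{div}_x\mathsf A\!\int v\psi F\,dv=-\zeta_\varepsilon\frac{R^3}{r^2|Y|}\int_{(y+P)\cap\partial\mathcal O}\int(v\cdot n)_+(\psi-\psi_n)F\,dv\,dS.\tag{4.1}$$

### 4.1. A priori estimates

Assume that, on an initial part of $[0,t_0]$,
$$\|F\|_X\le K,\qquad\|F-\mathcal M^0\|_3\le\kappa_0,\qquad\|F\|_4\le\ell^{-1/2}.\tag{4.2}$$
By (3.1), $|U-U^0|\le C(\kappa_0+\varepsilon)$. So $U$ stays in a fixed compact set of states on which (2.3) holds. On this set $w\mathcal M_U$ and its $U$-derivatives have Gaussian decay, and $\nu^4\mathcal M_U^{-1}\le CM_1^{-1}$.

**Lemma 4.1.** *There is a constant $C_1$, independent of $K$, with the following property. For each $K$, if $\kappa_0$ and $\varepsilon$ are small enough, then (4.2) implies*
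$$\|F\|_X\le C_1,\qquad\|F\|_{X,4}\le C,\qquad\|f\|_3^2\le C(\ell+R).$$

*Proof.* *Step 1: Pointwise bounds.* The difference $f^0=F-\mathcal M^0$ vanishes initially and solves
$$Df^0+\nu[\mathcal M^0]f^0=Q^+(F+\mathcal M^0,f^0)-F\nu[f^0]-D\mathcal M^0.$$
By (3.8), $|f^0|_\infty$ is a subsolution with datum $C\ell$. It has $S\le C$ and $\Lambda\le C\kappa_0$. Lemma 3.4(i) gives
$$\int\nu^3w^{-1}\mathsf r\,dv+\int_{\mathcal V(y)}\nu^3|f^0|_\infty\,dv\le\omega,\tag{4.3}$$
where $\omega$ is as small as we wish once $\kappa_0$ and $\varepsilon$ are small.

In the next three statements, $c_0$ and $C_0$ are independent of $K$.

- Since $F\ge0$ and $\mathcal V(y)$ contains a half-space, (4.3) gives $\nu[F]\ge c_0\nu$.
- On the boundary, (4.3) gives $\mathcal PF\le C_0M$. Hence $wF\le C_0+\mathsf r$ everywhere.
- The function $\mathsf r/w$ is bounded in $X$ and small in $L^1(dv)$. So (3.7) and (3.8) give $\|\nu^{-1}Q^+(F,F)\|_X\le C_0$ for small $\omega$.

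Duhamel's formula for $DF+\nu[F]F=Q^+(F,F)$ now yields $\|F\|_X\le C_1$.

At distance at least $Nr$ from the particles, the complement of $\mathcal V(y)$ has solid angle at most $CN^{-2}$. Hence, for any given $\kappa$, if $N$ is large and $\kappa_0,\varepsilon$ are small, then
$$\int\nu|f|_\infty^2M_1^{-1}\,dv\le\kappa\qquad\text{where }\operatorname{dist}(y,\partial\mathcal O)\ge Nr.\tag{4.4}$$

*Step 2: Pointwise bounds for the differences.* We have
$$D\partial^jF+\nu[F]\partial^jF=\partial^jQ^+(F,F)-[\partial^j,\nu[F]]F.$$
By (3.2), (3.3) and (3.8), the function $|F|_k$ is a subsolution with datum $\|F(0)\|_{X,k}$, for $k=3,4$. Lemma 3.4(ii) gives
$$\|F(t)\|_{X,k}^2\le C\Big(1+\sup_{t'\le t}\int_{\mathcal O}\int\nu^4|F|_k^2\,dv\Big).\tag{4.5}$$
Thus $\|F\|_{X,3}\le C$, with a constant independent of $\kappa_0$. Put $Z(t)=1+\sup_{t'\le t}\|F\|_{X,4}$, so that $Z\le C\ell^{-1/2}$. By (3.5) and (4.1),
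$$|U|_3+|\nabla_{t,x}U|_2\le C,\qquad|U|_4+|\nabla_{t,x}U|_3\le CZ.\tag{4.6}$$

Let $\mathcal M'$ denote the derivative of $\mathcal M_U$ with respect to $U$. For $|j|=4$ write
$$\partial^j\mathcal M=\mathcal M'\,\partial^jU+N_j.$$
By the fundamental theorem of calculus and the Leibniz rule, $N_j$ is a finite sum of products $\Psi\prod_i\partial^{j_i}U$. Here $1\le|j_i|\le3$ and $\sum_i|j_i|=4$, the factors may be translated, and $\Psi$ is a smooth function of neighbouring translates of $U$. To see this for the terms $\varepsilon\,\partial U\,\partial^jU$, note that $\varepsilon\partial^jU$ is a difference of translates of third order differences. Now (4.6) and Lemma 3.1 imply
$$\|f\|_{X,3}+\|N_j\|_{X,0}\le C,\quad\|\mathcal M\|_{X,4}\le CZ,\quad\|D\mathcal M\|_{X,3}+\|DN_j\|_{X,0}\le C\ell Z.\tag{4.7}$$
We also have $|D\mathcal M^{-1}|\le C\ell M_1^{-1}$ and $\|f(0)\|_{X,3}\le C\varepsilon$.

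*Step 3: Distance from local equilibrium.* For $|j|\le3$, the function $g=\partial^jf$ solves
$$Dg+Lg=-[\partial^j,L]f+\partial^jQ(f,f)-\partial^jD\mathcal M.\tag{4.8}$$
Let $\varpi=\mathcal M^{-1}+c_1M_1^{-1}$ with a small constant $c_1$. By (3.9),
$$\int\frac{gLg}{M_1}\,dv\ge\int(c\nu-C)\frac{g^2}{M_1}\,dv.$$
Combining this with (3.10), we obtain
$$\int gLg\,\varpi\,dv\ge c\int\frac{\nu g^2}{M_1}\,dv-C\Big|\int\psi g\,dv\Big|^2.$$

We test (4.8) with $\varpi g$ and estimate the other terms as follows.

- The boundary has measure at most $C\ell$. The boundary term and the term containing $D\varpi$ are therefore at most $C\ell$.
- By (4.7), $\|D\mathcal M\|_{-,3}^2\le C\ell^2Z^2\le C\ell$.
- The set excluded in (4.4) has measure at most $CN^3r\lambda$. So (3.2) and (3.6) give $\|Q(f,f)\|_{-,3}^2\le C\kappa\|f\|_{+,3}^2+C_\kappa\ell$.
- The commutator vanishes for $j=0$. Otherwise (3.1) and (3.3) bound its $\|\cdot\|_-$ norm by $\kappa'\|f\|_{+,3}+C_{\kappa'}\|f\|_+$.

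Choose $\kappa'$ small, sum over $j$ with a large weight on $j=0$, and then choose $\kappa$ small. For a quantity $\mathcal E\simeq\|f\|_3^2$ we get
$$\frac{d\mathcal E}{ds}+c\|f\|_{+,3}^2\le C\ell+C\sum_{|j|\le3}\|m_j\|_{L^2(\mathcal O)}^2,\qquad m_j=\int\psi\,\partial^jf\,dv.\tag{4.9}$$

It remains to estimate the moments $m_j$. Their averages $\mathsf Am_j=\partial^j(U-\mathsf AU)$ have norm at most $C\varepsilon Z\le C\sqrt\ell$.

For the oscillating part let $h=Dg+g$. Let $g'$ solve $Dg'+g'=1_{\mathcal O}h$ on the whole torus, with zero datum. By (4.8),
$$\|h\|_-\le C(\|f\|_{+,3}+\sqrt\ell),\qquad w|h|_0+w|g'|_0\le C\nu.$$
The difference $g-g'$ solves the homogeneous equation in $\mathcal O$. With $m_j'=\int\psi g'\,dv$ it follows that
$$|m_j-m_j'|_0\le C\varepsilon+CV,\qquad V(y)=\int e^{-\tau_b}\nu^3w^{-1}\,dv.$$
By (3.11), $V\le C\lambda+C\min\{1,r^2|y|^{-2}\}$ on $Y$. Hence $\int_{\mathcal O}V^2\le C\int_{\mathcal O}V\le C\lambda$.

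Taking the Fourier transform in $(s,y)$, we have the averaging estimate
$$\Big|\int\frac{\psi\,\hat h\,dv}{1+i(\sigma+v\cdot\xi)}\Big|^2\le\frac C{1+|\xi|}\int\frac{|\hat h|^2}{\nu M_1}\,dv.$$
This bounds $m_j'$ in $L^2_sH^{1/2}_y$. Moreover $\|(1-\mathsf A)m_j'\|_{L^2}^2\le CR\|m'_j\|_{H^{1/2}}^2$. Altogether,
$$\sum_j\|m_j\|_{L^2}^2\le C\ell+\gamma(s),\qquad\int_0^s\gamma\le CR\int_0^s\big(\|f\|_{+,3}^2+\ell\big).$$
Insert this in (4.9) and integrate. Since $R\to0$ and $s\le t_0/\ell$, we find
$$\int_0^s\|f\|_{+,3}^2\,ds'\le C.\tag{4.10}$$
In particular $\int\gamma\le CR$. Now (4.9) reads $\mathcal E'+c\mathcal E\le C\ell+C\gamma$, and so $\mathcal E\le C(\ell+R)$.

*Step 4: The highest order.* For $|j|=4$ let
$$H_j=\partial^jF-N_j=\mathcal M'\,\partial^jU+\partial^jf.$$
Since $L\mathcal M'=0$ and $DF=-Lf+Q(f,f)$, we have
$$DH_j+LH_j=q_j-DN_j,\qquad q_j=\partial^jQ(f,f)-[\partial^j,L]f.$$
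Here $\int\psi q_j\,dv=0$. By (3.2), (3.4), (3.6) and (4.7), $\|q_j\|_-\le CZ\|f\|_{+,3}$.

Test with $H_j/\mathcal M$. The source $q_j$ pairs only with $H_j^\perp$, which (3.10) controls. Because $\|H_j\|_{X,0}\le CZ$, the boundary term and the terms with $DN_j$ and $D\mathcal M^{-1}$ are at most $C\ell Z^2$. Thus
$$\frac d{ds}\int_{\mathcal O}\int\frac{H_j^2}{\mathcal M}\,dv\le C\big(\ell+\|f\|_{+,3}^2\big)Z^2.$$
By (4.5) and (4.7), it follows that
$$Z^2\le C+C\int_0^s\big(\ell+\|f\|_{+,3}^2\big)Z^2\,ds'.$$
Gronwall's lemma and (4.10) give $Z\le C$. ∎

### 4.2. Convergence proof

*Proof of Theorem 2.1.* We may assume $C_1\ge\|F(0)\|_X$. Take $K=C_*C_1$, and fix $\kappa_0$ according to Lemma 4.1. Let $t_\varepsilon\le t_0$ be the supremum of the times up to which the solution exists and satisfies (4.2). It is positive by Lemma 3.3.

*Step 1: Compactness.* By (4.6), the functions $U=U_\varepsilon$ are uniformly Lipschitz in $(t,x)$. Extend them as constants in time after $t_\varepsilon$. Along a subsequence, $t_\varepsilon\to t_1$ and $U_\varepsilon$ converges uniformly to a Lipschitz function with datum $U^0(0)$.

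*Step 2: The Brinkman term.* As in Step 1 of Lemma 4.1, $|f|_\infty$ is a subsolution with datum $C\ell$. Now $\Lambda\le C\sup\|f\|_2\to0$. Lemma 3.4(i) shows that
$$\int_{v\cdot n>0}\nu^3|F-\mathcal M|\,dv\to0\quad\text{uniformly on the boundary}.$$
Up to lattice translations of its pieces, $(y+P)\cap\partial\mathcal O$ is one copy of $r\partial T$. Also $|Y|/R^3\to8$. The right side of (4.1) therefore equals $-\zeta(0,\mathcal F,\mathcal H)(U_\varepsilon)+o(1)$. In the flux on the left we may replace $F$ by $\mathcal M$, since $\|f\|\to0$.

So the limit solves (2.1) on $[0,t_1]$. This system is symmetrizable and has a smooth source, so its Lipschitz solutions are unique. The limit is therefore $U^0$.

*Step 3: Continuation.* We have shown that $\sup_{t<t_\varepsilon}\|F-\mathcal M^0\|\to0$ along the full sequence. By (3.1) and the bound on $\|F\|_{X,4}$, the same holds for $\|\cdot\|_3$. For small $\varepsilon$, the last two inequalities of (4.2) thus hold with a margin, and their left sides are continuous in time. Since $\|F\|_X\le C_1$, Lemma 3.3 extends the solution and the first inequality beyond $t_\varepsilon$. Hence $t_\varepsilon=t_0$. ∎

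## 5. Homogenization for large particles

We now write $F=MG$. Norms of a function $g$ mean the corresponding norms of $Mg$. Put $\langle g\rangle=\int gM\,dv$ and $(g,g')=\int_{\mathcal O}\langle gg'\rangle$. The boundary condition becomes $g=\mathcal Pg:=\sqrt{2\pi}\langle(v\cdot n)_+g\rangle$ for $v\cdot n<0$.

Let $\Gamma$ be the symmetric bilinear operator with $M\Gamma(g,g)=Q(Mg,Mg)$. Then $\Gamma(1,g)=-\frac12\mathcal Lg$. We decompose
$$g=\Pi g+g^\perp,\qquad\Pi g=\varrho+\mathsf j\cdot v+\vartheta\,\frac{|v|^2-3}2,$$
where $\Pi$ is the orthogonal projection onto $\ker\mathcal L$. The boundary dissipation is
$$b(g)^2=\int_{\partial\mathcal O}\big\langle(v\cdot n)_+(g-\mathcal Pg)^2\big\rangle.$$
Let $\bar g$ be the function that equals, on each cell, the mean of $\varrho$ over the fluid part of that cell. Put $g^\circ=g-\bar g$.

With $r_+=\max\{r,1\}$, in both cases
$$\delta=\ell/\lambda\to0,\quad\mathrm{Re}=\eta\delta\lambda^{-1/2},\quad\lambda r_+\le1,\quad\lambda R^2\le1,\quad\varepsilon\le\delta,\quad\ell\le\delta.$$

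Functions on $Y$ extend into the particle with a scale invariant bound for the gradient. So the Sobolev–Poincaré inequality
$$\Big\|\chi-\frac1{|Y|}\int_Y\chi\Big\|_{L^6(Y)}\le C\|\nabla\chi\|_{L^2(Y)}\tag{5.1}$$
holds uniformly. In case (S) it implies Allaire's inequality [All90]
$$\sqrt\lambda\,\|\chi\|_{L^2}\le C\|\nabla\chi\|_{L^2},\qquad\chi\in H^1_0(\mathcal O).\tag{5.2}$$
Indeed, extend $\chi$ by zero, use the inequality on $P$, and restrict its left side to the particle to bound the mean.

### 5.1. A uniform coercivity estimate

We regularize the moments at the scale of the mean free path. Let $\Delta^*=\Delta+\frac13\nabla\operatorname{div}$.

In case (S), we solve in $\mathcal O$
$$\varrho^\sharp-\Delta\varrho^\sharp=\varrho,\qquad\mathsf j^\sharp-\Delta^*\mathsf j^\sharp=\mathsf j,\qquad\vartheta^\sharp-\Delta\vartheta^\sharp=\vartheta,\tag{5.3}$$
with $n\cdot\nabla\varrho^\sharp=0$, $\mathsf j^\sharp=0$ and $\vartheta^\sharp=0$ on $\partial\mathcal O$. Let $g^\sharp$ be the element of $\ker\mathcal L$ with these coefficients.

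In case (E), we solve $1_{\mathcal O}\varrho^\sharp-\Delta\varrho^\sharp=1_{\mathcal O}\varrho$ on $\mathbb T$, and likewise for the other two moments. If $g$ is extended by $g^\sharp$ into the particles, then (5.3) holds on $\mathbb T$.

Let $d_1,d_2,d_3$ be the $H^1$ norms of $\nabla\varrho^\sharp,\nabla\mathsf j^\sharp,\nabla\vartheta^\sharp$, and let $d$ be their sum. Elliptic regularity gives
$$d_1\le C\big(\|\nabla\varrho^\sharp\|_{L^2}+\|\Delta\varrho^\sharp\|_{L^2}\big),$$
and similarly for $d_2$ and $d_3$. In case (S) this follows by summing local estimates on unit balls, since $\mathcal O$ is uniformly smooth. Define the seminorm
$$[g]=\|g^\perp\|_++d+\sqrt\lambda\,\|(\mathsf j^\sharp,\vartheta^\sharp)\|_{L^2}.$$
It vanishes on constants and is invariant under lattice translations. By (5.3) and the Poincaré inequality on the cells,
$$\|g-g^\sharp\|_+\le C[g],\qquad\|g^\circ\|_+\le C\lambda^{-1/2}[g].\tag{5.4}$$

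**Proposition 5.1.** *For each $K$ there is a symmetric bilinear form $\mathcal E$, with $\mathcal E(g,g)\simeq\|g\|^2$ and*
$$|\mathcal E(g,g')-(g,g')|\le C\lambda^{-1/2}[g]\,\|g'\|,\tag{5.5}$$
*that has the following property. Let $g$ and $\nu^{-1}h$ be bounded in $X$, and suppose that*
$$Dg+\rho\mathcal Lg=h,\qquad\Pi h=0,\qquad K^{-1}\le\rho(s,y)\le K,$$
*with diffuse reflection. Then*
$$\frac d{ds}\mathcal E(g,g)+c\big([g]^2+b(g)^2\big)\le C\|h\|_-^2.\tag{5.6}$$

*Proof.* Green's formula and (3.10) give
$$\frac d{ds}\|g\|^2+c\big(\|g^\perp\|_+^2+b(g)^2\big)\le C\|h\|_-^2.$$
Put $e=\|g^\perp\|_++b(g)+\|h\|_-$, so that $\|Dg\|_-\le Ce$. It suffices to find a bounded quadratic form $I$ whose polarization obeys the bound in (5.5) and which satisfies
$$\frac{dI}{ds}+c[g]^2\le Ce^2.$$
We then add a small multiple of $I$ to $\|g\|^2$.

*Step 1: Case (S).* Let $B=\frac12v(|v|^2-5)$. The conservation laws are
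$$\partial_s\varrho+\operatorname{div}\mathsf j=0,\quad\partial_s\mathsf j+\nabla(\varrho+\vartheta)+\operatorname{div}\langle Ag^\perp\rangle=0,\quad\partial_s\vartheta+\tfrac23\operatorname{div}\big(\mathsf j+\langle Bg^\perp\rangle\big)=0,\tag{5.7}$$
and the mass flux through $\partial\mathcal O$ vanishes. For $\chi\in H^1(\mathcal O)$,
$$\Big|\int\mathsf j\cdot\nabla\chi\Big|=\Big|\int\chi\operatorname{div}\mathsf j^\sharp+\Delta^*\mathsf j^\sharp\cdot\nabla\chi\Big|\le Cd_2\|\chi\|_{H^1}.$$
Similarly, $\nabla\varrho$ and $\nabla\vartheta$ are bounded in $H^{-1}$ by $Cd$. Therefore
$$\|\partial_s\varrho^\sharp\|_{H^1}\le Cd_2,\qquad\|\partial_s(\mathsf j^\sharp,\vartheta^\sharp)\|_{H^1}\le C(d+e).\tag{5.8}$$

We test the equation with
$$\Phi_1=v\cdot\nabla\varrho^\sharp,\qquad\Phi_2=A:\nabla\mathsf j^\sharp,\qquad\Phi_3=B\cdot\nabla\vartheta^\sharp.$$
Each satisfies $\langle v\cdot n\,\Phi_i\rangle=0$ on the boundary. The boundary terms therefore involve only $g-\mathcal Pg$, and they are at most $Cb(g)d$. Computing Gaussian moments, we find that $(\Pi g,v\cdot\nabla\Phi_i)$ equals, for $i=1,2,3$ respectively,
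$$\int(\varrho+\vartheta)\Delta\varrho^\sharp,\qquad\int\mathsf j\cdot\Delta^*\mathsf j^\sharp,\qquad\frac52\int\vartheta\,\Delta\vartheta^\sharp.$$
By (5.3) these are at most $-cd_1^2+Cd_3^2$, $-cd_2^2$ and $-cd_3^2$.

For the time derivatives, $(g,\partial_s\Phi_1)=\int\mathsf j\cdot\nabla\partial_s\varrho^\sharp\le Cd_2^2$. The functions $\partial_s\Phi_2$ and $\partial_s\Phi_3$ pair only with $g^\perp$, and contribute at most $Ce(d+e)$. All remaining terms are at most $Ced$.

For $I_1=(g,c_1\Phi_1+\Phi_2+\Phi_3)$ with $c_1$ small, we obtain
$$\frac{dI_1}{ds}+cd^2\le Ce^2.\tag{5.9}$$
By (5.2), $[g]\le C(d+e)$. The polarization bound follows from $\langle\Phi_i\rangle=0$ and (5.4). So we may take $I=I_1$.

*Step 2: Case (E).* By (5.1) and scaling, the difference between $\chi\in H^1(\mathbb T)$ and its cell mean has squared norm at most $Cr\|\nabla\chi\|_{L^2}^2$, both on $\partial\mathcal O$ and on the particles. Hence
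$$\begin{gathered}\|\chi\|_{L^2(\partial\mathcal O)}+\|\chi\|_{L^2(\mathbb T\setminus\mathcal O)}\le o(1)\|\chi\|_{H^1},\\ \sqrt\lambda\,\|\chi\|_{L^2}\le C\big(\|\chi\|_{L^2(\partial\mathcal O)}+\|\nabla\chi\|_{L^2}\big).\end{gathered}\tag{5.10}$$

Let $\mathsf t^2=\int_{\partial\mathcal O}\langle(v\cdot n)_+(g-g^\sharp)^2\rangle$. An element of $\ker\mathcal L$ that is constant on a half-space is constant. By finite dimensionality,
$$\|(\mathsf j^\sharp,\vartheta^\sharp)\|_{L^2(\partial\mathcal O)}\le Cb(g^\sharp)\le C(\mathsf t+e).\tag{5.11}$$
Together with (5.10), this gives $[g]\le C(d+\mathsf t+e)$. For $v\cdot n<0$ we have $g-g^\sharp=\mathcal P(g-g^\sharp)+(\mathcal Pg^\sharp-g^\sharp)$. So on that part of the boundary
$$|g-g^\sharp|\le\nu^2k(y),\qquad\|k\|_{L^2(\partial\mathcal O)}\le C(\mathsf t+e).\tag{5.12}$$

On $\mathbb T$, the extension of $g$ solves the equation with the additional source
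$$1_{\mathbb T\setminus\mathcal O}\,Dg^\sharp-(v\cdot n)(g-g^\sharp)\,dS.$$
Let $\sigma$ be the $H^{-1}(\mathbb T)$ norm of its velocity moments up to order three. We repeat Step 1 on $\mathbb T$. There are no boundary terms, and $C\sigma$ is added to the right sides of (5.8). This gives (5.9) with $e+\sigma$ in place of $e$. By (5.10) and (5.12),
$$\sigma\le o(1)\big(\|Dg^\sharp\|+\mathsf t+e\big),\qquad\|Dg^\sharp\|\le C(d+e+\sigma),$$
with norms on $\mathbb T$. Thus $\sigma\le o(1)(d+\mathsf t+e)$, and
$$\frac{dI_1}{ds}+cd^2\le Ce^2+o(1)\mathsf t^2.$$

To control $\mathsf t$, let $\chi(y,v)=\exp(-\tau_b(y,-v))$. Then $v\cdot\nabla\chi=\chi$, and $\chi=1$ on the boundary for $v\cdot n>0$. Apply Green's formula to $I_2=\int_{\mathcal O}\langle\chi(g-g^\sharp)^2\rangle$. By (3.11) and (5.12), the boundary term over $v\cdot n<0$ is at most $C\lambda(\mathsf t+e)^2$. The volume terms are at most $C(d+e+\sigma)^2$. Therefore
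$$\frac{dI_2}{ds}+\tfrac12\mathsf t^2\le C(d^2+e^2).$$
We take $I=I_1+c_2I_2$ with $c_2$ small. The polarization of $I_2$ is at most $C[g]\|g'\|$ by (5.4). ∎

Put $[g]_2^2=\sum_{|j|\le2}[\partial^jg]^2$, and assume in addition that $|\rho|_2\le K$. Apply (5.6) to $\partial^jg$. The commutator $[\partial^j,\rho]\mathcal Lg$ is orthogonal to $\ker\mathcal L$. By (3.1) and (3.3), its $\|\cdot\|_-$ norm is at most $\kappa[g]_2+C_\kappa[g]$. Summing with a large weight on $j=0$, we obtain
$$\frac d{ds}\mathcal E_2(g)+c\big([g]_2^2+b(g)^2\big)\le C\|h\|_{-,2}^2,\qquad\mathcal E_2(g)=\sum_{|j|\le2}c_j\,\mathcal E(\partial^jg,\partial^jg)\simeq\|g\|_2^2.\tag{5.13}$$

### 5.2. A priori estimates

The nonlinear term is controlled by
$$\mathcal N(f)=(\lambda r_+)^{-1/2}\|f^\circ\|_{X,2}+\lambda^{-1}[f]_2.$$
Let $N_g(y)=\langle\nu|g^\circ|_2^2\rangle^{1/2}$.

**Lemma 5.2.** *We have*
$$\|\Gamma(f^\circ,g^\circ)\|_{-,2}\le C\mathcal N(f)[g]_2,\qquad\sup_y\int_{B_1(y)\cap\mathcal O}N_g\le C(r_+/\lambda)^{1/2}[g]_2.$$

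*Proof.* By (3.2) and (3.6), $\|\Gamma(f^\circ,g^\circ)\|_{-,2}\le CR^{-3/2}\|N_fN_g\|_{L^2(Y)}$. Also $N_f\le C\|f^\circ\|_{X,2}$. In case (E), both claims now follow from (5.4) and $R\le1$.

In case (S) put $\mathsf d_g=R^{3/2}[g]_2=(r/\lambda)^{1/2}[g]_2$. Split $g^\circ$ into $g-g^\sharp$, the deviation of $g^\sharp$ from its cell mean, and a part that is constant in $y$ on each cell. By (5.1), (5.4) and Minkowski's inequality,
$$N_g\le a_g+a'_g+Cr^{-1/2}\mathsf d_g,\qquad\|a_g\|_{L^2(Y)}+\|a_g'\|_{L^6(Y)}\le C\mathsf d_g.$$
This proves the second claim. With norms on $Y$, it also gives
$$\|N_fN_g\|_{L^2}\le C\big(\|N_f\|_{L^\infty}+\|N_f\|_{L^3}+r^{-1/2}\|N_f\|_{L^2}\big)\mathsf d_g.$$
By (5.4), $r^{-1/2}\|N_f\|_{L^2}\le C\lambda^{-1}[f]_2$. We may replace $a_f$ by $\min\{a_f,\|N_f\|_{L^\infty}\}$. Since $1\le r\le R$, this yields
$$\|N_f\|_{L^3}\le\|N_f\|_{L^\infty}+CRr^{-1/2}\mathsf d_f\le\|N_f\|_{L^\infty}+C\lambda^{-1}[f]_2.$$
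The first claim follows. ∎

The equation for $G$ reads
$$DG+\bar G\,\mathcal LG=\Gamma(G^\circ,G^\circ).\tag{5.14}$$
Assume that, on an initial time interval of arbitrary length,
$$\bar G\ge K^{-1},\qquad|\bar G|_2\le K,\qquad\mathcal N(G)\le\kappa_0.\tag{5.15}$$

**Lemma 5.3.** *If $\kappa_0=\kappa_0(K)$ is small, the following bounds hold with constants independent of the interval. For every constant $k$ and all $s_1\le s_2$,*
$$\|G(s_2)-k\|_2^2+\int_{s_1}^{s_2}[G]_2^2\,ds\le C\|G(s_1)-k\|_2^2.\tag{5.16}$$
*Moreover,*
$$\|\partial G\|_2+\ell^{-1}\|\partial_sG\|_2\le C\eta,\tag{5.17}$$
$$[G]_2+b(G)\le C\eta\ell\lambda^{-1/2},\qquad\|G^\circ\|_{+,2}\le C\eta\delta,\tag{5.18}$$
$$\|G^\circ\|_{X,2}\le C\eta\delta\sqrt{r_+}.\tag{5.19}$$
*In particular, $\mathcal N(G)\le C\,\mathrm{Re}$.*

*Proof.* *Step 1: Energy.* Apply (5.13) to $G-k$. By Lemma 5.2 the source can be absorbed, and
$$\frac d{ds}\mathcal E_2(G-k)+c\big([G]_2^2+b(G)^2\big)\le0.\tag{5.20}$$
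This gives (5.16). Taking $k=1$ gives $\int[G]_2^2\,ds\le C\eta^2$.

*Step 2: Derivatives.* Let $H=\partial_iG$ and $S=G+G(\cdot+2Re_i)$, or let $H=\ell^{-1}\partial_sG$ and $S=2G$. The second choice is justified by Lemma 3.3, and its datum is $-\eta v\cdot\nabla_xp_0$. In both cases $H$ satisfies the boundary condition, $\|H(0)\|_2\le C\eta$, and
$$DH+\tfrac12\bar S\,\mathcal LH=-\tfrac12\bar H\,\mathcal LS+\Gamma(S^\circ,H^\circ).$$
The function $|\bar H|_2$ is constant in $y$ and at most $C\|H\|_2$. The $\|\cdot\|_{-,2}$ norm of the right side is therefore at most $C[G]_2\|H\|_2+C\kappa_0[H]_2$. By (5.13),
$$\frac d{ds}\mathcal E_2(H)\le C[G]_2^2\,\mathcal E_2(H).$$
Gronwall's lemma and Step 1 give (5.17).

*Step 3: Dissipation at a fixed time.* Let $g=\partial^j(G-1)$ with $|j|\le2$. The functions $\mathsf A\bar g$ and $\bar g$ agree at the cell centres. By (3.5) and (5.17),
$$|\nabla_{s,y}\mathsf A\bar g|_0\le C\eta\ell,\qquad|\mathsf A\bar g-\bar g|_0\le C\eta\varepsilon.\tag{5.21}$$
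Conservation of mass and (5.4) give
$$|(\partial_sg,g)|=\Big|(\partial_sg,g-\mathsf A\bar g)+\int_{\mathcal O}\langle vg^\circ\rangle\cdot\nabla\mathsf A\bar g\Big|\le C\eta\ell\big(\lambda^{-1/2}[g]+\eta\varepsilon\big).$$
By (5.5), the same bound holds for $\mathcal E(\partial_sg,g)$. So (5.20) yields
$$[G]_2^2+b(G)^2\le C\eta\ell\lambda^{-1/2}[G]_2+C\eta^2\ell\varepsilon.$$
As $\varepsilon\le\ell/\lambda$, this proves (5.18).

*Step 4: Pointwise bound.* The function $f=G-\mathsf A\bar G$ satisfies the boundary condition and
$$Df+\bar G\,\mathcal Lf=\Gamma(G^\circ,G^\circ)-D\mathsf A\bar G.$$
By (3.8) and (5.21), $M|f|_0$ is a subsolution with datum
$$a=C\big(\eta\delta+\kappa_0\sup_s\|G^\circ\|_{X,2}\big).$$
By (3.1) and (3.3), $M|f|_2$ is a subsolution with datum $a+\sup_s(\kappa\|f\|_{X,2}+C_\kappa\|f\|_{X,0})$. For both functions, Lemma 5.2 and (5.18) give $\Lambda\le C\eta\delta\sqrt{r_+}$.

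Apply Lemma 3.4(ii) to the first function and then to the second. Choosing first $\kappa$ and then $\kappa_0$ small, we obtain (5.19). ∎

### 5.3. Convergence proof

*Proof of Theorem 2.2.* Let $p$ solve (2.5). Choose $K$ such that $1+\eta p\ge2/K$ and $|1+\eta p|_2\le K/2$ for all times and all small $\varepsilon$. Let $t_\varepsilon\le\infty$ be the supremum of the times up to which the solution exists and satisfies (5.15). All quantities in (5.15) are continuous in time, and $\mathcal N(G(0))\le C\,\mathrm{Re}$. Hence $t_\varepsilon>0$.

*Step 1: Extraction of convergent subsequences.* Fix $t_1<\infty$ and consider times up to $\min\{t_1,t_\varepsilon\}$. By (5.16) and (5.17), the function $p_\varepsilon=(\bar G-1)/\eta$ satisfies $|p_\varepsilon|_3\le C$. Its cell values are thus uniformly Lipschitz. By (5.18), $J_\varepsilon$ is bounded in $L^\infty L^2$, and $\|G-1-\eta p_\varepsilon\|\le C\eta\delta$.

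For smooth $\varphi$, conservation of mass reads
$$\frac d{dt}\int_{\Omega_\varepsilon}\frac{\langle G\rangle-1}\eta\,\varphi\,dx=\int J_\varepsilon\cdot\nabla_x\varphi\,dx.$$
This gives equicontinuity in time, up to errors that vanish with $\varepsilon$. Along a subsequence, the time intervals converge, $p_\varepsilon\to\tilde p$ uniformly, and $J_\varepsilon\rightharpoonup J$. The limit $\tilde p$ is continuous and Lipschitz in $x$, and
$$\partial_t\tilde p+\operatorname{div}J=0,\qquad\tilde p(0)=p_0.$$
Let $\tilde\rho$ be the uniform limit of $\bar G$.

In the next two steps, test functions depend on $(t,x)$ and have compact support in the limiting time interval. Integration in $t$ is understood.

*Step 2: Darcy's law in case (E).* Let $m_G$ be the cellwise mean of $\Pi G$, and put $f=G-\mathsf Am_G$. As in (5.21),
$$\|D\mathsf Am_G\|_{X,2}+\|\mathsf Am_G-m_G\|_{X,2}\le C\eta\ell=C\lambda\eta\delta.$$
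The Poincaré inequality on the cells and (5.18) give $\|f\|_2\le C\sqrt\lambda\,\eta\delta$. By (5.19), $\|f\|_{X,2}\le C\eta\delta$.

By (5.14), $M|f|_\infty/(\eta\delta)$ is therefore a subsolution with $S\le C$, $\Lambda\le C\sqrt\lambda$ and datum $C(\lambda+\eta\delta)$. Lemma 3.4(i) gives, uniformly on the boundary,
$$\big\langle1_{v\cdot n>0}\,\nu^3|G-m_G|\big\rangle=o(\eta\delta).\tag{5.22}$$

Test the equation for $G-1$ with $\varphi\cdot v$, and divide by $\eta\ell$. By (5.18),
$$\int\tilde p\operatorname{div}_x\varphi+o(1)=\frac1{\eta\ell}\int_{\partial\mathcal O}\big\langle(v\cdot n)_+(v+\sqrt{\pi/2}\,n)(G-1)\big\rangle\cdot\varphi.$$
The boundary has measure $C\ell/\delta$. By (5.22) we may replace $G$ by $m_G$. Freezing $\varphi$ on each particle costs $O(\lambda r)$.

The density and temperature parts of $m_G$ produce constant multiples of $n$, whose integral over a particle vanishes. The part $\mathsf j\cdot v$ produces
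$$\frac1{\sqrt{2\pi}}\Big(I+\big(1+\tfrac\pi2\big)n\otimes n\Big)\mathsf j.$$
The right side thus converges to $\int\mathcal R_0J\cdot\varphi$. Hence $\mathcal R_0J=-\nabla_x\tilde p$.

*Step 3: Darcy's law in case (S).* Let $(W,q)$ be the cell-periodic solution of
$$-\Delta W+\nabla q=\lambda e_k,\quad\operatorname{div}W=0\ \text{ in }\mathcal O,\qquad W=0\ \text{ on }\partial\mathcal O,\qquad\int_Yq=0.$$
By Allaire's theorem on the dilute limit of the permeability [All91], the cell mean of $W$ tends to $\mathcal R^{-1}e_k$ as $r/R\to0$.

By (5.2), $\|W\|_{L^2}\le C$ and $\|\nabla W\|_{L^2}\le C\sqrt\lambda$. In particular $W\rightharpoonup\mathcal R^{-1}e_k$ in $L^2(\Omega)$. Local Stokes regularity at scale $r$, followed by the trace and Poincaré inequalities, gives
$$\|\nabla^2W\|_{L^2}+\|\nabla q\|_{L^2}\le\frac{C\sqrt\lambda}r,\qquad\|\nabla W\|_{L^2(\partial\mathcal O)}\le C\sqrt{\frac\lambda r},\qquad\|q\|_{L^2}\le\frac C{\sqrt{rR}}.\tag{5.23}$$

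Put $\Sigma_\varepsilon=(\eta\ell)^{-1}\langle AG\rangle:\nabla W$. By (5.18) it is bounded in $L^\infty L^1$. Test the momentum equation in (5.7) with $\varphi W$, where $\varphi$ is scalar, and divide by $\eta\ell$. Since $\operatorname{div}W=0$, we get
$$\int\varphi\,\Sigma_\varepsilon=-\int p_\varepsilon W\cdot\nabla_x\varphi+O(\delta).$$
Therefore $\Sigma_\varepsilon\to\mathcal R^{-1}e_k\cdot\nabla_x\tilde p$ in the sense of measures.

Next, test (5.14) with $\Phi=\varphi\,\hat A:\nabla W$ and divide by $\eta\ell$. The linear collision term gives $\int\bar G\varphi\,\Sigma_\varepsilon$. Since $\langle\hat A\rangle=0$ and $\langle v\hat A\rangle=0$, the transport terms involve only $G^\circ$, and the boundary term involves only $G-\mathcal PG$. By Lemmas 5.2 and 5.3 and by (5.23):

- the boundary term is $O(r^{-1/2})$;
- the term with $\Gamma(G^\circ,G^\circ)$ is $O(\mathrm{Re})$;
- the terms with derivatives of $\varphi$ are $O(\delta)$;
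- the pairing of $G^\perp$ with $\nabla^2W$ is $O(r^{-1})$.

By isotropy, $\langle\Pi G\;v\cdot\nabla(\hat A:\nabla W)\rangle=\mu\,\mathsf j\cdot\Delta W$ with $\mathsf j=\langle vG\rangle$. Consequently
$$\int\bar G\varphi\,\Sigma_\varepsilon=\frac\mu{\eta\ell}\int\varphi\,\mathsf j\cdot(\nabla q-\lambda e_k)+o(1).$$

The term containing $q$ measures the compressibility of the gas near the particles. It corresponds to the term for which [HKS21] needs the low Mach number assumption. Here conservation of mass, (5.17) and (5.23) give
$$\frac1{\eta\ell}\int\varphi\,\mathsf j\cdot\nabla q=\frac1{\eta\ell}\int\varphi q\,\partial_s\langle G\rangle-\frac1\eta\int q\,\mathsf j\cdot\nabla_x\varphi=O(\|q\|_{L^2})\to0.$$
Since $\lambda/\ell=1/\delta$ and $\bar G\to\tilde\rho$ uniformly, we conclude that $\mu J=-\tilde\rho\,\mathcal R^{-1}\nabla_x\tilde p$.

*Step 4: Continuation to all times.* In both cases $\tilde p$ solves the uniformly parabolic equation (2.5). An $L^2$ estimate gives uniqueness among solutions that are Lipschitz in $x$. Hence $\tilde p=p$ and $J=\rho u$, and the full sequence converges. By (3.1),
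$$|p_\varepsilon-p|_2\to0\quad\text{uniformly up to time }\min\{t_1,t_\varepsilon\}.$$

Let $p_\infty$ be the mean of $p_0$. For $t_1\le t<t_\varepsilon$, estimate (5.16) with $k=1+\eta p_\infty$ gives
$$|p_\varepsilon(t)-p_\infty|_2\le C|p_\varepsilon(t_1)-p_\infty|_2+C\delta,$$
with $C$ independent of $t_1$. Let first $\varepsilon\to0$ and then $t_1\to\infty$. Since $p(t)\to p_\infty$, it follows that $|p_\varepsilon-p|_2\to0$ uniformly on $[0,t_\varepsilon)$.

For small $\varepsilon$, all three inequalities in (5.15) therefore hold with a margin, the last one by (2.4). By (5.19) the solution is bounded in $X$. Lemma 3.3 then excludes $t_\varepsilon<\infty$.

The asserted convergences follow from (5.18) and (5.19). For the convergence in $X$ when $m=0$, note that $\delta\sqrt{r_+}\le\mathrm{Re}$. ∎
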